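\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\CL{{\mathcal L}}
\def\CR{{\mathcal R}}
\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\ve{\varepsilon}

\begin{document}

\title[Slater Determinants and Fibonacci Zeta Values]{Slater Determinants and the Irrationality of Fibonacci Zeta Values}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The sum of the reciprocals of the cubes of the Fibonacci numbers is proved to be irrational. In addition, $1$ and the normalized $q$-analogues of $\zeta(3)$, $\zeta(5)$ and $\zeta(7)$ are proved to be linearly independent over $\QQ$ whenever $0<|q|<1$ and $q+1/q$ is an integer. The proofs use symmetrized Slater determinants of Stieltjes transforms, written as Hankel determinants and as Selberg type integrals.
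\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a positive integer and $Q=\pm1$, and assume that $D:=P^2-4Q>0$. Denote the roots of $x^2-Px+Q$ by $\alpha$ and $\beta$, with $\alpha>1$. The associated Lucas sequences are
$$
 U_n:=\frac{\alpha^n-\beta^n}{\sqrt D},\qquad V_n:=\alpha^n+\beta^n .
$$
For $P=1$ and $Q=-1$ they are the Fibonacci numbers $F_n$ and the Lucas numbers $L_n$. This paper concerns the Fibonacci zeta function
$$
 \zeta_F(s):=\sum_{n=1}^\infty \frac1{F_n^s},
$$
and related series, at odd integers $s$.

The even values are tied to modular forms. They are transcendental, as Duverney, Nishioka, Nishioka and Shiokawa \cite{DNNS} deduced from Nesterenko's theorem; see also \cite{ESS}. Andr\'e-Jeannin \cite{AJ} proved in 1989 that $\zeta_F(1)$ is irrational, and Bundschuh and V\"a\"an\"anen \cite{BV} gave a quantitative form of this result. As far as we know, the irrationality of $\zeta_F(s)$ has remained open for each odd $s\ge3$. We settle the case $s=3$, which is the Fibonacci counterpart of Ap\'ery's theorem. For a companion family we reach the exponents five and seven as well: the numbers
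$$
 1,\qquad \sum_{n=1}^\infty \frac{(-1)^nL_n}{F_n^3},\qquad
 \sum_{n=1}^\infty \frac{L_n}{F_n^5},\qquad
 \sum_{n=1}^\infty \frac{(-1)^nL_n}{F_n^7}
$$
are linearly independent over $\QQ$.

For distinct points $t_1,\ldots,t_m$, called nodes, put $T(x):=(x-t_1)\cdots(x-t_m)$. Given a linear functional $\CL$ on the rational functions with denominator $T$, and a polynomial $w$, we define
\begin{equation}\label{eq:Delta}
 \Delta_N:=\det\left[\CL\left(\frac{w(x)\,x^{i+j}}{T(x)}\right)\right]_{i,j=0}^{N-1}.
\end{equation}
Dimitrov and Xu \cite{DX} studied the determinant in which a measure is multiplied by $T$. They expressed it in three ways, as a Slater determinant divided by a Vandermonde determinant, as a Hankel determinant, and as a Selberg type integral, and they read off different properties from the different forms. We follow this plan with $T$ in the denominator, a modification that goes back to Uvarov \cite{Uv}. The functional is chosen so that its Stieltjes transform at the nodes gives the tails of the series under study. The Slater form then shows that $\Delta_N$ is a polynomial of degree at most $m$ in the sum of the series. The Hankel form controls its denominator. The integral, or its discrete counterpart, shows that it is small.

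Hankel determinants were introduced into the arithmetic of $q$-series by B\'ezivin \cite{Be}, and their cyclotomic factors were exploited in \cite{KRVZ}. Their multiple integrals were used for irrationality proofs by Zudilin \cite{Zu} and Brown \cite{Br}. The closest earlier work is Fauzan's preprint on $\zeta(5)$ \cite{Fa}. From it we take the device of a rational weight in which every pole contributes the unknown constant, with the poles grouped into residue classes, and our second construction is a $q$-analogue of the one used there. What is particular to our setting is that the rationality of the series gives an analytic description of the determinant in \emph{both} real embeddings of a quadratic field. No result of these papers is needed in the proofs.

Section 2 contains the statements and Section 3 the proofs. In Section 4 we restate the second theorem for odd $q$-zeta values, and in Section 5 we specialize to some familiar sequences.

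\section{Main results on reciprocal sums}

The parameters $P$ and $Q$ are always as in the introduction.

\begin{thm}\label{thm:cubes}
For $\ve=1$ and for $\ve=-1$, the number
$$
 \sum_{n=1}^\infty \frac{\ve^n}{U_n^3}
$$
is irrational.
\end{thm}

The choice $P=1$, $Q=-1$, $\ve=1$ gives the following.

\begin{cor}
The number $\zeta_F(3)=2.17258\ldots$ is irrational.
\end{cor}

For higher exponents we consider, for odd $s\ge3$ and $0<|q|<1$, the series
$$
 S_s(q):=\sum_{n=1}^\infty g_s(q^n),\qquad g_s(x):=\frac{x^{(s-1)/2}(1+x)}{(1-x)^s}.
$$

\begin{thm}\label{thm:357}
Let $q$ be a real number such that $0<|q|<1$ and $q+q^{-1}\in\ZZ$. Then
$$
 q^{-1}-q,\qquad S_3(q),\qquad S_5(q),\qquad S_7(q)
$$
are linearly independent over $\QQ$.
\end{thm}

If $q=\beta/\alpha$, then $q+q^{-1}=QP^2-2$, $q^{-1}-q=QP\sqrt D$, and
$$
 g_s(q^n)=D^{-s/2}\,Q^{n(s-1)/2}\,\frac{V_n}{U_n^s}.
$$
Hence Theorem \ref{thm:357} has the following consequence.

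\begin{cor}\label{cor:357}
The numbers
$$
 1,\qquad \sum_{n=1}^\infty\frac{Q^nV_n}{U_n^3},\qquad
 \sum_{n=1}^\infty\frac{V_n}{U_n^5},\qquad
 \sum_{n=1}^\infty\frac{Q^nV_n}{U_n^7}
$$
are linearly independent over $\QQ$.
\end{cor}

Theorem \ref{thm:357} depends on the symmetry $g_s(1/x)=-g_s(x)$. The terms of $\zeta_F(s)$ have no such symmetry when $s$ is odd, and our estimates do not reach $\zeta_F(5)$. Both theorems are statements over $\QQ$. We do not prove that the sums lie outside $\QQ(\sqrt D)$.

\section{Proofs of the main results}

The first subsection collects the tools common to both proofs, and each of the other two treats one theorem. We write $y_+=\max(y,0)$, $\varphi$ for Euler's function, $\Phi_d$ for the $d$-th cyclotomic polynomial, and $V(t_1,\ldots,t_m)=\prod_{i<j}(t_j-t_i)$.

\subsection{Lemmas}

The first lemma is the version, for division by $T$, of the identities in \cite{DX}.

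\begin{lem}\label{lem:forms}
Let $N\ge m$, $f_i(t)=\CL\big(w(x)x^i/(x-t)\big)$ and $\nu_i=\CL(w(x)x^i)$. Then
\begin{equation}\label{eq:slater}
 \Delta_N=\pm\frac{\det\big[f_i(t_1),\ldots,f_i(t_m),\nu_i,\ldots,\nu_{i+N-m-1}\big]_{i=0}^{N-1}}{V(t_1,\ldots,t_m)}.
\end{equation}
If $\CL(wF)=\int F\,d\mu$ for a finite signed measure $\mu$ on a compact interval that contains no node, then
\begin{equation}\label{eq:selberg}
 \Delta_N=\frac1{N!}\int V(x_1,\ldots,x_N)^2\prod_{k=1}^N\frac{d\mu(x_k)}{T(x_k)}.
\end{equation}
\end{lem}

\begin{proof}
Evaluation at the nodes shows that the coefficient matrix of the $m$ polynomials $T(x)/(x-t_j)$ has determinant $\prod_jT'(t_j)/V=\pm V$. Adjoining the monic polynomials $x^lT(x)$, $0\le l<N-m$, does not change this determinant. Using these $N$ polynomials in place of $x^j$ in the columns of \eqref{eq:Delta} gives \eqref{eq:slater}. Heine's formula \eqref{eq:selberg} follows by expanding the two Vandermonde determinants; see \cite[p.~27]{Sz}.
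\end{proof}

Denominators will be estimated from the partial fraction decomposition
\begin{equation}\label{eq:pf}
 \CL\left(\frac FT\right)=\sum_{j=1}^m\frac{F(t_j)}{T'(t_j)}\,Y_j+\CL(\widetilde F),
 \qquad Y_j:=\CL\left(\frac1{x-t_j}\right),
\end{equation}
where $\widetilde F$ is the quotient of the polynomial $F$ on division by $T$. We call the two terms on the right the \emph{node part} and the \emph{polynomial part}.

\begin{lem}\label{lem:val}
Let $v$ be a valuation and let $p_k$ be a monic polynomial of degree $k$ for $0\le k<N$. If
\begin{equation}\label{eq:weights}
 v\big(\CL(wp_kp_l/T)\big)\ge-\tfrac12(c_k+c_l),\qquad 0\le k,l<N,
\end{equation}
then $v(\Delta_N)\ge-(c_0+\cdots+c_{N-1})$.
\end{lem}

\begin{proof}
We have $\Delta_N=\det[\CL(wp_kp_l/T)]$, and every term in the expansion of this determinant satisfies the bound.
\end{proof}

To verify \eqref{eq:weights} we use, at the nodes where $p_k$ does not vanish, the numbers
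$$
 \kappa_k(j):=v\big(T'(t_j)\big)-2v\big(p_k(t_j)\big).
$$
If $p_kp_l$ does not vanish at $t_j$, then
\begin{equation}\label{eq:kappa}
 v\left(\frac{p_k(t_j)p_l(t_j)}{T'(t_j)}\right)=-\frac{\kappa_k(j)+\kappa_l(j)}2 .
\end{equation}

Let $u$ and $X$ be indeterminates, and let $\CR$ be the ring obtained from $\ZZ[u,u^{-1}]$ by inverting all cyclotomic polynomials. For a cyclotomic polynomial $\varpi$, let $v_\varpi$ be the order at $\varpi$, extended to $\QQ(u)[X]$ by taking the minimum over the coefficients. The next lemma is the Liouville inequality that we need.

\begin{lem}\label{lem:norm}
Fix a real quadratic unit $u_0$ with $|u_0|<1$ and a number $\xi\in\QQ(u_0)$. Let $\sigma$ be the conjugation of $\QQ(u_0)$. Suppose that, for infinitely many $m$, we have $\Delta\in\CR[X]$ of degree at most $m$ and a product $\Omega$ of $o(m^3)$ cyclotomic polynomials, such that $v_\varpi(\Omega\Delta)\ge0$ for every $\varpi$ and $\delta:=\Delta(u_0,\xi)\ne0$. Then
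$$
 |\delta\,\sigma(\delta)|\ge|u_0|^{\deg\Omega+o(m^3)}.
$$
\end{lem}

\begin{proof}
Cyclotomic polynomials are monic, so $\Omega\Delta\in\ZZ[u,u^{-1},X]$. Choose a positive integer $b$ for which $b\xi$ is an algebraic integer. Then $b^m\Omega(u_0)\delta$ is a nonzero algebraic integer, and its norm has absolute value at least $1$. For $|x|<1$, M\"obius inversion gives
$$
 |\Phi_d(x)|\le\prod_{k\ge1}(1-|x|^k)^{-1},\qquad |\Phi_d(1/x)|=|x|^{-\varphi(d)}|\Phi_d(x)|.
$$
Since $\sigma(u_0)=\pm1/u_0$, the norm of $\Omega(u_0)$ has absolute value at most $|u_0|^{-\deg\Omega}e^{o(m^3)}$.
\end{proof}

The degree of $\Omega$ will be computed from the standard asymptotic formulas
\begin{equation}\label{eq:phi}
 \sum_{d\ge1}\varphi(d)(y-cd)_+\sim\frac{y^3}{\pi^2c^2},\qquad
 \sum_{d\le y,\ d\ \mathrm{odd}}\varphi(d)\sim\frac{2y^2}{\pi^2},\qquad y\to\infty,
\end{equation}
where $c>0$ is fixed. The first sum is at most $y^3/c^2$ for all $c$ and $y$, so its asymptotics may be summed over an arithmetic progression of values of $c$.

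Finally, we need a well-known substitute for positivity when a weight changes sign.

\begin{lem}\label{lem:sign}
In the setting of \eqref{eq:selberg}, let the nodes be real, and let $\mu$ have a real density that is nonzero almost everywhere and changes sign $r$ times. For each $M>r$ there is an $N$ with $M-r\le N\le M$ and $\Delta_N\ne0$.
\end{lem}

\begin{proof}
Put $\langle g,h\rangle=\int gh\,d\mu/T$. We may assume that $\Delta_M=0$. Among the nonzero real polynomials orthogonal to all polynomials of degree less than $M$, choose $p$ of least degree $N$, so that $N<M$. There is a polynomial $\rho$ of degree $r$ with $\rho\,d\mu/T\ge0$. Then $\langle p,p\rho\rangle>0$, which forces $N+r\ge M$.

Suppose that $\Delta_N=0$. Then some $g\ne0$ of degree less than $N$ is orthogonal to all polynomials of degree less than $N$. Any $h$ of degree less than $M$ can be written as $Ap+R$ with $\deg R<N$, and $\langle g,h\rangle=\langle p,Ag\rangle+\langle g,R\rangle=0$ because $\deg(Ag)<M$. This contradicts the choice of $p$.
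\end{proof}

\subsection{Reciprocal cubes}

In this subsection
$$
 u=\alpha^{-1},\qquad q=Qu^2=\beta/\alpha,\qquad z=\ve u^3 .
$$
We put
$$
 \xi=\sum_{n=1}^\infty\frac{z^n}{(1-q^n)^3}=D^{-3/2}\sum_{n=1}^\infty\frac{\ve^n}{U_n^3},
$$
and denote by $H_j$ the sum of the first $j$ terms of $\xi$. The two series agree term by term. Define
$$
 \CL(F):=\frac12\sum_{n=1}^\infty z^n\,\frac{d^2}{dy^2}\Big[y^2F(q^ny)\Big]_{y=1},
 \qquad t_j:=q^{-j},\quad 1\le j\le m .
$$
Since $\frac12\big(y^2/(1-cy)\big)''=(1-cy)^{-3}$, we obtain
\begin{equation}\label{eq:values1}
 \CL(x^k)=\binom{k+2}2\frac{zq^k}{1-zq^k},\qquad Y_j=-q^jz^{-j}(\xi-H_j).
\end{equation}
Let $m$ tend to infinity through multiples of $3$. We write $\delta$ for the determinant \eqref{eq:Delta} with
$$
 N=m,\qquad w(x)=x^a,\qquad a=\lfloor\sqrt m\rfloor .
$$
Implied constants may depend on $P$ and $Q$.

The functional is not positive. The purpose of the factor $x^a$ is to make a single term dominate in the discrete counterpart of \eqref{eq:selberg}, namely the confluent Vandermonde determinant with triple points $q,q^2,\ldots,q^{m/3}$.

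\begin{prop}\label{prop:size1}
For large $m$ we have $\delta\ne0$ and $|\delta|=|u|^{(11/9+o(1))m^3}$.
\end{prop}

\begin{proof}
Write $1/T(x)=(-1)^mq^{m(m+1)/2}W(x)$, where $W(x)=\prod_{j=1}^m(1-q^jx)^{-1}$. The polynomials
$$
 \psi_{i,r}(x)=(1-q^{-i}x)^r\prod_{j=1}^{i-1}(1-q^{-j}x)^3,\qquad 1\le i\le m/3,\quad 0\le r\le2,
$$
have degrees $0,1,\ldots,m-1$. The product of their leading coefficients has absolute value $|q|^{-m^3/18+O(m^2)}$. Therefore
\begin{equation}\label{eq:G}
 |\delta|=|q|^{m^3/2+m^3/9+O(m^2)}\,|\det G|,\qquad G:=\big[\CL(x^aW\psi_{i,r}\psi_{i',r'})\big].
\end{equation}

Put $\lambda=zq^a$. The $n$-th term of the series for an entry of $G$ is
$$
 \frac{\lambda^n}2\,\frac{d^2}{dy^2}\Big[y^{a+2}\,(W\psi_{i,r}\psi_{i',r'})(q^ny)\Big]_{y=1}.
$$
It vanishes if $n<\max(i,i')$, because of a triple zero at $y=1$. If $n\ge\max(i,i')$, the function $(W\psi_{i,r}\psi_{i',r'})(q^ny)$ is holomorphic and bounded on $|y|\le1/|q|$, uniformly in all indices. By Cauchy's inequality the term is then $O(a^2|\lambda|^n)$.

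For $n=i=i'$, these terms form a $3\times3$ matrix $\lambda^iB_i$. The entries of $B_i$ are $O(a^2)$. They vanish when $r+r'>2$, and when $r+r'=2$ they are equal to
$$
 W(q^i)\prod_{j=1}^{i-1}(1-q^j)^6,
$$
whose absolute value lies between two positive constants. Hence $|\det B_i|$ also lies between two positive constants, and the entries of $B_i^{-1}$ are $O(a^4)$.

Divide the row and the column of $G$ with index $(i,r)$ by $|\lambda|^{i/2}$. The result is $B+E$, where $B$ is block diagonal with blocks $\pm B_i$ and every entry of $E$ is $O(a^2|\lambda|^{1/2})$. Thus
$$
 \|B^{-1}E\|=O\big(ma^6|q|^{a/2}\big)\to0 .
$$
For large $m$ it follows that $2^{-m}\le|\det(I+B^{-1}E)|\le2^m$. Consequently $\det G\ne0$ and $\log|\det G|=O(am^2)=o(m^3)$. Since $|q|=u^2$, the claim follows from \eqref{eq:G}.
\end{proof}

We turn to the second real embedding.

\begin{prop}\label{prop:conj}
If $\sum\ve^n/U_n^3$ is rational, then $\delta\in\QQ(\sqrt D)$ and
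$$
 |\sigma(\delta)|\le e^{O(m\log m)}.
$$
\end{prop}

\begin{proof}
By hypothesis $\xi-H_j\in\QQ\sqrt D$, so that
$$
 \sigma(\xi-H_j)=-(\xi-H_j)=-\sum_{n=1}^\infty\frac{z^{n+j}}{(1-q^{n+j})^3}.
$$
Moreover $\sigma(q)=q^{-1}$ and $\sigma(z)=zq^{-3}$. By \eqref{eq:values1},
$$
 \sigma(t_j)=q^j,\qquad \sigma(Y_j)=g(q^j),\qquad g(x):=x^2\sum_{n=1}^\infty\frac{z^n}{(1-q^nx)^3},
$$
and $g$ is holomorphic in $|x|<1/|q|$.

The entries of the determinant are $\CL(x^k/T)$ with $k\le3m$. The conjugate of the node part of such an entry is
$$
 \frac1{2\pi i}\int_{|x|=1}\frac{x^kg(x)\,dx}{\prod_{j=1}^m(x-q^j)}=O(1).
$$
The coefficients of the quotient of $x^k$ by $\prod_{j}(x-q^j)$ are Taylor coefficients of $W$, which is uniformly bounded on the unit circle. Also $\sigma(\CL(x^l))=O((l+1)^2)$, since $|\sigma(zq^l)|\ge\alpha^3$. Hence the conjugate of each entry is $O(m^3)$, and the bound follows by expanding the determinant.
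\end{proof}

Now regard $u$ as an indeterminate, keep $q=Qu^2$ and $z=\ve u^3$, and replace $\xi$ by $X$ in \eqref{eq:values1}. By \eqref{eq:pf} this defines a functional with values in $\QQ(u)[X]$. The Vandermonde determinant of the nodes is a unit of $\CR$, so \eqref{eq:slater} shows that \eqref{eq:Delta} becomes an element $\Delta$ of $\CR[X]$ of degree at most $m$. It satisfies $\Delta(\alpha^{-1},\xi)=\delta$.

\begin{prop}\label{prop:den1}
There is a product $\Omega$ of $O(m^2\log m)$ cyclotomic polynomials in $u$ such that $v_\varpi(\Omega\Delta)\ge0$ for every $\varpi$ and
$$
 \deg\Omega\le\left(\frac14+\frac{242}{27\pi^2}+o(1)\right)m^3 .
$$
\end{prop}

\begin{proof}
Fix $\varpi$ and put $v=v_\varpi$. Let $d$ be the order of $q$ modulo $\varpi$. For $j\ge1$ the polynomial $1-q^j$ is squarefree, so $v(1-q^j)$ equals $1$ if $d\mid j$ and $0$ otherwise. In particular, $v(Y_j)\ge-3$ for all $j$, and $v(Y_j)\ge0$ for $j<d$.

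We use the basis
$$
 p_k(x)=\prod_{m-k<j\le m}(x-t_j),\qquad 0\le k<m .
$$
Let $j\le m-k$. At least $\lfloor k/d\rfloor$ of the indices in $(m-k,m]$ are congruent to $j$ modulo $d$, and at most $\lfloor(m-1-k)/d\rfloor$ of the indices in $[1,m-k]$ other than $j$ are. Hence
$$
 \kappa_k(j)\le\Big\lfloor\frac{m-1-k}d\Big\rfloor-\Big\lfloor\frac kd\Big\rfloor .
$$
Let $\Lambda_n$ be the monic least common multiple of the polynomials $1-zq^k$, $0\le k\le n$. The quotient of $x^ap_kp_l$ by $T$ has coefficients in $\ZZ[u,u^{-1}]$ and degree less than $a+\min(k,l)$. So the polynomial part of $\CL(x^ap_kp_l/T)$ has valuation at least $-v(\Lambda_{a+\min(k,l)})$. Together with \eqref{eq:kappa}, this proves \eqref{eq:weights} for
$$
 c_k=3\cdot\mathbf 1_{\{m-k\ge d\}}+\Big(\Big\lfloor\frac{m-1-k}d\Big\rfloor-\Big\lfloor\frac kd\Big\rfloor\Big)_++v(\Lambda_{a+k}).
$$

To sum the middle term, split $\{0,\ldots,m-1\}$ into residue classes modulo $d$. A class with $\ell$ elements contributes $\sum_{r\ \mathrm{odd}}(\ell-r)_+$, where $r$ is positive, and the sum of $(\ell-r)_+$ over all classes is $(m-rd)_+$. By Lemma \ref{lem:val} we may therefore take, up to sign,
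$$
 \Omega=\prod_{d=1}^m\Phi_d(q)^{e_d}\prod_{k=0}^{m-1}\Lambda_{a+k},\qquad
 e_d=3(m+1-d)+\sum_{r\ \mathrm{odd}}(m-rd)_+ .
$$
Each $\Phi_d(q)$ has at most two irreducible factors, $e_d=O(m^2/d)$, and $\Lambda_n$ has $O(n)$ irreducible factors. This gives the stated number of factors.

Since $\sum_{r\ \mathrm{odd}}r^{-2}=\pi^2/8$, formula \eqref{eq:phi} shows that the first product has degree
$$
 2\sum_d\varphi(d)e_d\sim\left(\frac6{\pi^2}+\frac14\right)m^3 .
$$
Next, $1-zq^k=1\mp u^{2k+3}$ is, up to sign, the product of the $\Phi_h(\pm u)$ over the divisors $h$ of $2k+3$. Thus only odd $h\le2n+3$ occur in $\Lambda_n$, and both signs can occur only if $3h\le2n+3$. By \eqref{eq:phi},
$$
 \deg\Lambda_n\le\frac2{\pi^2}\Big(1+\frac19+o(1)\Big)(2n)^2 .
$$
The second product therefore has degree at most $(80/(27\pi^2)+o(1))m^3$. Adding the two degrees finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cubes}]
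Assume that the sum is rational. By Propositions \ref{prop:size1} and \ref{prop:conj},
$$
 0<|\delta\,\sigma(\delta)|\le\alpha^{-(11/9+o(1))m^3}.
$$
Lemma \ref{lem:norm}, with $u_0=\alpha^{-1}$, and Proposition \ref{prop:den1} then give
$$
 \frac{11}9\le\frac14+\frac{242}{27\pi^2}.
$$
The left side exceeds $1.22$ and the right side is less than $1.16$, a contradiction.
\end{proof}

\subsection{The exponents three, five and seven}

Let $q$ be as in Theorem \ref{thm:357}. It is a real quadratic unit with $\sigma(q)=q^{-1}$. Fix integers $b_3,b_5,b_7$, not all zero, and put
$$
 f(x)=b_3g_3(x)+b_5g_5(x)+b_7g_7(x)=\sum_{k=1}^\infty\gamma_kx^k .
$$
The $\gamma_k$ are integers, $f(1/x)=-f(x)$, and the only pole of $f$ is at $x=1$, of order $3$, $5$ or $7$. In this subsection
$$
 \xi=\sum_{n=1}^\infty f(q^n),\qquad H_j=\sum_{n=1}^jf(q^n),
$$
and implied constants may depend on $q$ and $f$.

The function $E(x)=\sum_{n\in\ZZ}f(q^nx)$ is meromorphic on $\CC\setminus\{0\}$, and its poles are exactly the powers of $q$. It satisfies $E(1/x)=-E(x)$ and
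\begin{equation}\label{eq:laurent}
 E(x)=\sum_{k=1}^\infty\gamma_k\,\frac{x^k-q^kx^{-k}}{1-q^k},\qquad |q|<|x|<1 .
\end{equation}
We now work with rational functions of $y=x+x^{-1}$. Fix $\rho\in(|q|,1)$ and define
$$
 \CL(F):=\frac1{2\pi i}\int_{|x|=\rho}F(y)\,(x^{-1}-x)E(x)\,\frac{dx}x,
 \qquad t_j:=q^j+q^{-j},\quad 1\le j\le m .
$$
The nodes are integers outside $[-2,2]$. For $k\ge1$, the function $\chi_k(y)=(x^{-k}-x^k)/(x^{-1}-x)$ is a monic polynomial in $\ZZ[y]$ of degree $k-1$. On the contour we have $1/(t_j-y)=\sum_{k\ge1}q^{jk}\chi_k(y)$. Hence \eqref{eq:laurent} gives
\begin{equation}\label{eq:values2}
 \CL(\chi_k)=\gamma_k\frac{1+q^k}{1-q^k},\qquad
 Y_j=-\sum_{k=1}^\infty q^{jk}\CL(\chi_k)=H_j+H_{j-1}-2\xi .
\end{equation}
We take $w(y)=(y-2)^3$ in \eqref{eq:Delta}.

\begin{prop}\label{prop:size2}
For every large $m$ there is an integer $N=7m/6+O(1)$ such that $\delta:=\Delta_N$ satisfies
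$$
 0<|\delta|\le|q|^{(7/12+o(1))m^3}.
$$
\end{prop}

\begin{proof}
The function $\omega=(y-2)^3(x^{-1}-x)E(x)$ has no pole at $x=1$. It is holomorphic in $|q|<|x|<1/|q|$, invariant under $x\mapsto1/x$, real on the unit circle, and not identically zero. Moving the contour to the unit circle, we find
$$
 \CL(wF)=\frac1\pi\int_{-2}^2F(y)\,\frac{\omega\,dy}{\sqrt{4-y^2}} .
$$
This density has finitely many zeros and does not depend on $m$. Lemma \ref{lem:sign} with $M=\lfloor7m/6\rfloor$ provides $N$ with $\Delta_N\ne0$. For $|x|=1$ we have
$$
 |T(y)|=\prod_{j=1}^m|q|^{-j}|1-q^jx|^2\ge c\,|q|^{-m(m+1)/2}
$$
with a constant $c>0$. Now \eqref{eq:selberg} gives $|\Delta_N|\le|q|^{Nm(m+1)/2}e^{O(N^2)}$.
\end{proof}

As before, replace $q$ by the indeterminate $u$ and $\xi$ by $X$ in \eqref{eq:values2}. We have
\begin{equation}\label{eq:diff}
 t_j-t_{j'}=u^{-j}(1-u^{j-j'})(1-u^{j+j'}).
\end{equation}
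By \eqref{eq:slater}, the determinant becomes an element $\Delta$ of $\CR[X]$ of degree at most $m$, and $\Delta(q,\xi)=\delta$.

\begin{prop}\label{prop:den2}
Let $m\le N\le2m$ and $v=v_{\Phi_d}$. If $d>2N-m+3$, then $v(\Delta)\ge0$. For all $d$,
\begin{align*}
 -v(\Delta)\le{}&9(m-d)_++(2N-m-d)_+-(N-2d)_+\\
 &+\sum_{r\ge11,\ r\ \mathrm{odd}}\Big(m-\frac{rd}2\Big)_++O\Big(1+\frac{m^2}{d^2}\Big).
\end{align*}
\end{prop}

\begin{proof}
Call an index $j\in[1,m]$ \emph{low} if $j<d$ and \emph{high} otherwise. There are $n_0=(m+1-d)_+$ high indices. We have $v(Y_j)\ge0$ for low $j$ and $v(Y_j)\ge-7$ for high $j$.

Call $j$ \emph{special} if $d\mid2j$. Split the remaining indices into classes by the relation $j\equiv\pm j'\pmod d$. For nonspecial $j$ and $j'\ne j$, formula \eqref{eq:diff} shows that $v(t_j-t_{j'})$ equals $1$ if $j'$ is in the class of $j$, and $0$ otherwise. If the members of a class are $j_0<\cdots<j_{\ell-1}$, then
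\begin{equation}\label{eq:position}
 \frac{id}2<j_i<\frac{(i+1)d}2 .
\end{equation}
Thus $j_i$ is high exactly when $i\ge2$, and the sizes of any two classes differ by at most $1$. We define the \emph{level} of $j_i$ to be $2i+1-\ell$.

List the high indices, first the special ones and then the others in order of decreasing level. For $k\le n_0$, let $p_k$ be the product of $y-t_j$ over the first $k$ indices in the list. For $k>n_0$, put $p_k=y^{k-n_0}p_{n_0}$. We define the weights $c_k$, $0\le k<N$, as follows.
\begin{itemize}
\item If the $(k+1)$-st index in the list is special, $c_k=7+\max_jv(T'(t_j))$.
\item If it is not special and has level $h$, $c_k=1+(6+h)_+$.
\item If $k\ge n_0$, then $c_k=1$ for $k\ge m+d-N-3$, and $c_k=0$ otherwise.
\end{itemize}
We verify \eqref{eq:weights} in three steps.

\emph{The polynomial part.} The quotient of $wp_kp_l$ by $T$ has coefficients in $\ZZ[u,u^{-1}]$ and degree at most $k+l+3-m$. By \eqref{eq:values2}, its image under $\CL$ has valuation at least $-1$, and the valuation can be negative only if $k+l+3-m\ge d-1$. In that case $k$ and $l$ are both at least $m+d-N-3$, so $c_k,c_l\ge1$.

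\emph{The node part when $\max(k,l)\ge n_0$.} Here $wp_kp_l/T=F/T_0$, where $F$ has coefficients in $\ZZ[u,u^{-1}]$ and $T_0$ is the product of $y-t_j$ over the low indices. Two distinct low nodes are congruent modulo $\Phi_d$ only if their indices are $j$ and $d-j$, and then their difference has valuation $1$. The symmetry of $f$ gives $f(u^n)+f(u^{d-n})\equiv0\pmod{\Phi_d}$ for $0<n<d$. For $j<d/2$ it follows that
$$
 Y_{d-j}-Y_j=\sum_{n=j}^{d-j}f(u^n)+\sum_{n=j+1}^{d-j-1}f(u^n)\equiv0\pmod{\Phi_d}.
$$
The pair contributes
$$
 \frac{Y_jR(t_j)-Y_{d-j}R(t_{d-j})}{t_j-t_{d-j}},\qquad R(y)=\frac{F(y)(y-t_j)(y-t_{d-j})}{T_0(y)} .
$$
The values $R(t_j)$ and $R(t_{d-j})$ have nonnegative valuation and are congruent modulo $\Phi_d$. So this contribution has nonnegative valuation, as does that of each unpaired low node. This suffices, since all weights are nonnegative.

\emph{The node part when $k,l<n_0$.} By \eqref{eq:kappa}, it is enough to show that $\kappa_k(j)-v(Y_j)\le c_k$ whenever $k<n_0$ and $p_k(t_j)\ne0$. This is clear if the $(k+1)$-st index in the list is special. Suppose instead that it has level $h$ and belongs to a class of size $\ell^*$. As it is high, $h\ge5-\ell^*$.

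If $j$ is special, then $j=d/2$, and $p_k$ vanishes at every other node congruent to $t_j$. Hence $\kappa_k(j)\le0$, while $v(Y_j)\ge0$. If $j$ is not special, let its class have size $\ell$. The members of this class at which $p_k$ does not vanish are $j_0,\ldots,j_i$ for some $i$, and
$$
 \kappa_k(j)=(\ell-1)-2(\ell-1-i)=2i+1-\ell .
$$
If $i\ge2$, this is at most $h$ by the order of the list. If $i\le1$, it is at most $3-\ell\le4-\ell^*<h$. In both cases $\kappa_k(j)-v(Y_j)\le h+7\le c_k$. This completes the proof of \eqref{eq:weights}.

It remains to add the weights and apply Lemma \ref{lem:val}. They all vanish when $d>2N-m+3$. There are at most $2m/d$ special indices, each with weight $O(m/d)$. The number of $k$ with $c_k\ne0$ is
$$
 \min\big\{N,(m-d)_++(2N-m-d)_+\big\}+O(1),
$$
and the minimum equals $(m-d)_++(2N-m-d)_+-(N-2d)_+$. Finally, the terms $(6+h)_+$ coming from a class of size $\ell$ add up to
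$$
 \sum_{i=2}^{\ell-1}(7+2i-\ell)_+=8(\ell-2)_++\sum_{r\ge11,\ r\ \mathrm{odd}}(\ell-r)_+ .
$$
By \eqref{eq:position}, the sum of $(\ell-r)_+$ over all classes is the number of nonspecial indices greater than $rd/2$. It is at most $(m-rd/2)_++1$, and it is zero for $r\ge2m/d$. These estimates combine to give the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:357}]
A nontrivial relation would give $\xi\in\QQ\cdot(q^{-1}-q)$ for some choice of $b_3,b_5,b_7$ as above. Then $\sigma(\xi)=-\xi$, and $\sigma$ changes the sign of every number in \eqref{eq:values2}. The nodes are integers, so \eqref{eq:pf} shows that $\sigma(\delta)=(-1)^N\delta$. By Proposition \ref{prop:size2},
\begin{equation}\label{eq:final}
 0<|\delta\,\sigma(\delta)|\le|q|^{(7/6+o(1))m^3}.
\end{equation}

Let $\Omega=\prod_d\Phi_d^{e_d}$, where $e_d=(-v_{\Phi_d}(\Delta))_+$. Proposition \ref{prop:den2} gives $\sum e_d=O(m^2\log m)$, and its error terms contribute $O(m^2\log m)$ to $\deg\Omega$. By \eqref{eq:phi},
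$$
 \limsup_{m\to\infty}\frac{\deg\Omega}{m^3}\le
 \frac1{\pi^2}\Bigg(9+\Big(\frac43\Big)^3-\frac14\Big(\frac76\Big)^3+4\sum_{r\ge11,\ r\ \mathrm{odd}}\frac1{r^2}\Bigg).
$$
The last sum is less than the telescoping sum $\sum1/(r^2-1)=1/20$. The right side is therefore less than $11.18/\pi^2<1.14$. Since $1.14<7/6$, Lemma \ref{lem:norm} with $u_0=q$ contradicts \eqref{eq:final}.
\end{proof}

\section{Odd $q$-zeta values}

The usual $q$-analogue of the zeta function is the Lambert series
$$
 \zeta_q(s):=\sum_{k=1}^\infty\frac{k^{s-1}q^k}{1-q^k}=\sum_{n=1}^\infty\sum_{k=1}^\infty k^{s-1}q^{nk}.
$$
We normalize it by $\zeta_q^*(s):=(q^{-1}-q)^s\zeta_q(s)$. For integers $s\ge2$, this tends to $2^s(s-1)!\,\zeta(s)$ as $q\to1^-$.

The odd values were studied by Krattenthaler, Rivoal and Zudilin \cite{KRZ} in the case where $1/q$ is an integer. For those bases Jouhet and Mosaki \cite{JM} proved that one of $\zeta_q(3)$, $\zeta_q(5)$, $\zeta_q(7)$, $\zeta_q(9)$ is irrational. Theorem \ref{thm:357} concerns a different set of bases, and for these it yields statements about individual values.

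\begin{cor}
Let $q$ be real, $0<|q|<1$ and $q+q^{-1}\in\ZZ$. Then
$$
 1,\qquad \zeta_q^*(3),\qquad \zeta_q^*(5),\qquad \zeta_q^*(7)
$$
are linearly independent over $\QQ$. In particular, each of the last three numbers is irrational, and at most one of them belongs to $\QQ(q)$.
\end{cor}

\begin{proof}
The series $\sum_kk^{s-1}x^k$ is equal to $g_3$, $g_3+12g_5$ and $g_3+60g_5+360g_7$ for $s=3$, $5$ and $7$, respectively. So $\zeta_q(3)$, $\zeta_q(5)$, $\zeta_q(7)$ span the same space over $\QQ$ as $S_3(q)$, $S_5(q)$, $S_7(q)$. Since $(q^{-1}-q)^2$ is a nonzero integer, the independence follows from Theorem \ref{thm:357}. The last assertion holds because $\QQ(q)$ has dimension two.
\end{proof}

\section{Examples}

We write out the results for three families of parameters.

\subsection{Fibonacci numbers}
For $k\ge1$, take $P=L_k$ and $Q=(-1)^k$. Then $U_n=F_{kn}/F_k$ and $V_n=L_{kn}$. By Theorem \ref{thm:cubes}, the numbers
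$$
 \sum_{n=1}^\infty\frac1{F_{kn}^3}\qquad\hbox{and}\qquad\sum_{n=1}^\infty\frac{(-1)^n}{F_{kn}^3}
$$
are irrational for every $k$. By Corollary \ref{cor:357}, the numbers
$$
 1,\qquad\sum_{n=1}^\infty\frac{(-1)^{kn}L_{kn}}{F_{kn}^3},\qquad
 \sum_{n=1}^\infty\frac{L_{kn}}{F_{kn}^5},\qquad
 \sum_{n=1}^\infty\frac{(-1)^{kn}L_{kn}}{F_{kn}^7}
$$
are linearly independent over $\QQ$.

\subsection{Pell numbers}
The parameters $P=2$, $Q=-1$ give the Pell numbers $1,2,5,12,29,\ldots$, and $P=6$, $Q=1$ give the balancing numbers $1,6,35,204,\ldots$. For both sequences the sum of the reciprocal cubes is irrational.

\subsection{Hyperbolic sums}
Let $\tau>0$ be such that $P=2\cosh\tau$ is an integer, and let $Q=1$. Then $U_n=\sinh n\tau/\sinh\tau$ and $V_n/2=\cosh n\tau$ are values of the Chebyshev polynomials at $P/2$. The number
$$
 \sum_{n=1}^\infty\Big(\frac{\sinh\tau}{\sinh n\tau}\Big)^3
$$
is irrational, and the three numbers
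$$
 \sum_{n=1}^\infty\Big(\frac{\sinh\tau}{\sinh n\tau}\Big)^s\cosh n\tau,\qquad s=3,5,7,
$$
together with $1$ are linearly independent over $\QQ$.

\begin{thebibliography}{99}

\bibitem{AJ}
R. Andr\'e-Jeannin, Irrationalit\'e de la somme des inverses de certaines suites r\'ecurrentes,
\textit{C. R. Acad. Sci. Paris S\'er. I Math.} \textbf{308} (1989), 539--541.

\bibitem{Be}
J.-P. B\'ezivin, Sur les propri\'et\'es arithm\'etiques d'une fonction enti\`ere,
\textit{Math. Nachr.} \textbf{190} (1998), 31--42.

\bibitem{Br}
F. Brown, Mellin transforms, transfinite diameter and rational approximations of integrals, arXiv:2604.20741.

\bibitem{BV}
P. Bundschuh and K. V\"a\"an\"anen, Arithmetical investigations of a certain infinite product,
\textit{Compositio Math.} \textbf{91} (1994), 175--199.

\bibitem{DX}
D. K. Dimitrov and Y. Xu, Slater determinants of orthogonal polynomials, arXiv preprint, December 2014.

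\bibitem{DNNS}
D. Duverney, Ke. Nishioka, Ku. Nishioka and I. Shiokawa, Transcendence of Rogers--Ramanujan continued fraction and reciprocal sums of Fibonacci numbers,
\textit{Proc. Japan Acad. Ser. A} \textbf{73} (1997), 140--142.

\bibitem{ESS}
C. Elsner, S. Shimomura and I. Shiokawa, Algebraic relations for reciprocal sums of Fibonacci numbers,
\textit{Acta Arith.} \textbf{130} (2007), 37--60.

\bibitem{Fa}
A. Fauzan, $\zeta(5)$ is irrational, preprint, 2026, zenodo:22826419.

\bibitem{JM}
F. Jouhet and E. Mosaki, Irrationalit\'e aux entiers impairs positifs d'un $q$-analogue de la fonction z\^eta de Riemann, arXiv:0712.1762.

\bibitem{KRZ}
C. Krattenthaler, T. Rivoal and W. Zudilin, S\'eries hyperg\'eom\'etriques basiques, $q$-analogues des valeurs de la fonction z\^eta et s\'eries d'Eisenstein,
\textit{J. Inst. Math. Jussieu} \textbf{5} (2006), 53--79.

\bibitem{KRVZ}
C. Krattenthaler, I. Rochev, K. V\"a\"an\"anen and W. Zudilin, On the non-quadraticity of values of the $q$-exponential function and related $q$-series,
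\textit{Acta Arith.} \textbf{136} (2009), 243--269.

\bibitem{Sz}
G. Szeg\H{o}, \textit{Orthogonal Polynomials}, 4th edition, Amer. Math. Soc., Providence, RI, 1975.

\bibitem{Uv}
V. B. Uvarov, The connection between systems of polynomials orthogonal with respect to different distribution functions,
\textit{USSR Comput. Math. Math. Phys.} \textbf{9} (1969), no.~6, 25--36.

\bibitem{Zu}
W. Zudilin, A determinantal approach to irrationality,
\textit{Constr. Approx.} \textbf{45} (2017), 301--310.

\end{thebibliography}
\end{document}
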